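\documentclass[aps,preprint]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\begin{document}

\title{Complete Phase Separation of Dilute Bose Gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two dilute, repulsive Bose gases separate completely at zero temperature when the coupling between unlike atoms is larger than the geometric mean of the couplings between like atoms. We prove this from the many-body Hamiltonian, in the thermodynamic limit at fixed small density, for any masses and any nonnegative radial potentials of finite range, hard cores included. The pressure of the mixture is exactly the larger of the two pure pressures. Hence neither gas dissolves in the other, the transition between them is of first order, and the equation of state does not depend on the interspecies potential. We also bound the surface energy from below, find the Lee-Huang-Yang energy of the separated mixture, and show that the threshold is sharp.
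\end{abstract}
\maketitle

The first question raised by a mixture of two superfluids is whether they mix at all. Timmermans \cite{Tim} showed, within Gross-Pitaevskii theory, that repelling condensates separate into pure phases of equal pressure when their couplings satisfy $\lambda>\sqrt{\lambda_1\lambda_2}$, and he estimated the surface tension. The tension has since been computed more accurately in the same theory \cite{tension}. Mean-field theory cannot tell, however, whether quantum fluctuations leave a small solubility or favor a finely divided state, and approximate treatments find that they do alter the phase diagram near the threshold \cite{beyond}. The rigorous many-body theory of Bose mixtures \cite{MNO,Oli} has dealt with the miscible side. To our knowledge, their separation has not been derived from the many-body Hamiltonian in the thermodynamic limit \cite{earlier}.

In this paper we give such a derivation, and we find that at low density the separation is exact. We first show how the energy changes when atoms are removed from a gas or added to it. With these two operations we join states of a pure gas along an arbitrary surface at negligible cost. It then follows that dissolved atoms and phase boundaries both raise the energy above its exact bulk value. Bose-Einstein condensation is not assumed.

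The system consists of two species of bosons in a periodic cube $\Lambda$ of side $L$ in three dimensions, with
\begin{equation}
K=-\sum_i\kappa_i\nabla_i^2+\sum_{i<k}v_{ik}(|x_i-x_k|)-\mu_1N_1-\mu_2N_2 ,
\end{equation}
where $\kappa=\hbar^2/2m$. The index $j=1,2$ labels species, while $i$ and $k$ label particles. A particle label on $\kappa$, $v$, $a$ or $\lambda$ refers to the species of that particle. The three potentials are measurable, take values in $[0,\infty]$ and vanish beyond a distance $R_0$. Their scattering lengths define the couplings $\lambda_{ik}=4\pi(\kappa_i+\kappa_k)a_{ik}$. We write $\lambda_1,\lambda_2>0$ for like atoms and $\lambda$ for unlike atoms.

The pressure $p(\mu_1,\mu_2)$ is the limit of $-L^{-3}\inf K$. For the pure gas $j$ we call this quantity $p_{j,L}$ and its limit $p_j(\mu_j)$. We take as known that the limits exist and are the Legendre transforms of the convex energy densities $e(n_1,n_2)$ and $e_j(n)$ \cite{Ruelle}, and that $e_j(n)=\frac12\lambda_jn^2[1+o(1)]$ as $n\to0$ \cite{DLY,LSSY}. On the coexistence curve $p_1(\mu_1)=p_2(\mu_2)=P$ we put, in any fixed units,
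\begin{equation}
\mu=\sqrt{2P},\qquad \xi=\mu^{-1/2},\qquad n_{j,s}=\mu/\sqrt{\lambda_j},\qquad P_L=\max_j p_{j,L}.
\end{equation}
Then $\mu_j=\sqrt{\lambda_j}\,\mu[1+o(1)]$, and $\xi$ is of the order of the healing lengths. Positive constants $c$ and $C$ depend only on the masses and potentials.

Our main result is that {\it if $\lambda>\sqrt{\lambda_1\lambda_2}$, there is a $\mu_0>0$ such that}
\begin{equation}
p(\mu_1,\mu_2)=\max\{p_1(\mu_1),\,p_2(\mu_2)\}\qquad\text{for all }\mu_1,\mu_2\le\mu_0 .
\label{main}
\end{equation}
It follows from a bound that also describes the states. Take a point of the coexistence curve with $P$ small. Divide $\Lambda$ into cubic cells whose side $s$ is a suitable fixed multiple of $\xi$, and let $\mathcal M$ count the cells that contain both species. For $L/s$ a large integer, every state obeys
\begin{equation}
\av{K}+P_LL^3\ge c\mu\av{\mathcal M}-\mu .
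\label{mixed}
\end{equation}
If the state has $N_j\ge\alpha n_{j,s}L^3$ for both $j$, with $\alpha>0$ fixed, then for large $L$ also
\begin{equation}
\av{K}+P_LL^3\ge c\,\alpha^{2/3}P\xi L^2 .
\label{surface}
\end{equation}
Conversely, {\it if $\lambda<\sqrt{\lambda_1\lambda_2}$, then $p\ge(1+c)P$ on the coexistence curve for all small $P$}, so that Eq.~(\ref{main}) fails.

The difficulty is that the pure pressures are known only approximately, while Eq.~(\ref{main}) tolerates no error proportional to the volume. Every error must instead be proportional to the number of minority atoms or to the size of the phase boundary. To arrange this we treat states as probability laws. Replacing $\Psi$ by $|\Psi|$ does not raise the energy, so a state is a law with density $\Psi^2$, where $\Psi\ge0$ lies in $H^1$ for each particle number. We call $u_i=\nabla_i\ln\Psi$ the velocity of particle $i$. For a region $A$ we define
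\begin{align}
t(A)&=\sum_{x_i\in A}\kappa_i|u_i|^2,\qquad h(A)=t(A)+\frac12\sum_{x_i\in A}\sum_{k\ne i}v_{ik},\nonumber\\
w(A)&=h(A)-\mu_1N_1(A)-\mu_2N_2(A)+P_L|A| .
\end{align}
The excess $W(A)=\av{w(A)}$ is additive, and $W(\Lambda)=\av K+P_LL^3$. When some variables are integrated out, differentiation under the integral shows that the new velocity $\hat u_i$ of a tagged particle is the conditional expectation of $u_i$. Thus \cite{HO}
\begin{equation}
\av{|u_i|^2}=\av{|\hat u_i|^2}+\av{|u_i-\hat u_i|^2},
\label{forget}
\end{equation}
and forgetting information never raises the kinetic energy.

We work on the coexistence curve, with the scales
\begin{equation}
s=\epsilon^2\xi,\qquad \cN=\mu s^3,\qquad R=(\epsilon^2/\mu)^{1/3}.
\end{equation}
We take $\epsilon$ small, then $\mu$ small, and then $L$ so large that $|p_{j,L}-P|\le\mu^3$. The symbol $o(\cdot)$ refers to $\mu\to0$ at fixed $\epsilon$. In this limit $\cN\to\infty$, $R\to\infty$, $R/s\to0$ and $\mu R^2\to0$, while $\mu R^3=s^2/R^3=\epsilon^2$. For a cell $Q$, we write $3Q$ and $5Q$ for the concentric cubes of sides $3s$ and $5s$. Fixing all particles outside $Q$, and the numbers $N_j=\nu_js^3$ inside, defines a {\it sector}. There the state is an amplitude on $Q^N$, $N=N_1+N_2$, with no boundary condition. A sector is {\it normal} if $N\le M\cN$ and {\it overfull} otherwise, where $M$ is a constant fixed below.

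Our first estimate gives the energy released when particles are removed. In a normal sector, divide the particles into two sets $X$ and $Y$. For $i\in X$ let $b_i$ be any vector that does not depend on the positions of $Y$, and put $b_i=0$ for $i\in Y$. Call $i$ crowded, and put $\chi_i=1$, if it lies within $2R$ of another particle of $Q$ or of the boundary of $Q$. Otherwise put $\chi_i=0$. With $t'=\sum_i\kappa_i|u_i-b_i|^2$ and $t_X=\sum_{i\in X}\kappa_i|u_i|^2$, we claim that
\begin{equation}
\Big\langle\sum_i\kappa_i\chi_i|u_i-b_i|^2+{\sum}'v_{ik}\Big\rangle\ge\frac1{s^3}{\sum}'\lambda_{ik}-C\epsilon\av{t'+|Y|\left(\mu+t_X/\cN\right)},
\label{remove}
\end{equation}
where the primed sums run over the pairs in $Q$ with at least one member in $Y$. The freedom to choose $b_i$ is essential. By Eq.~(\ref{forget}), it lets us keep all the kinetic energy that the particles $X$ have once $Y$ is integrated out.

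To prove Eq.~(\ref{remove}) we first count the crowded particles. With the others fixed, particle $i$ is crowded on a fraction at most $C(NR^3/s^3+R/s)\le C\epsilon^2$ of $Q$. Splitting $\Psi$ into its mean over $x_i$ and a remainder, and using the Poincar\'e inequality, gives $\av{\chi_i}\le C\epsilon^2+Cs^2\av{|u_i|^2}$. Therefore
\begin{equation}
\Big\langle\sum_i\chi_i\Big\rangle\le C\epsilon^2\left(\cN+\av t/\mu\right).
\label{crowd}
\end{equation}
Next, let $U$ be the indicator of the shell $R_0<|x|<R$, normalized to unit integral, and let $\tilde v_{ik}=v_{ik}/(\kappa_i+\kappa_k)$. Dyson's lemma (Lemma 2.5 of Ref.~\cite{LSSY}) states that, on any domain star-shaped about the origin,
\begin{equation}
\int\left(|\nabla\psi|^2+\tilde v_{ik}\psi^2\right)\ge4\pi a_{ik}\int U\psi^2 .
\label{dyson}
\end{equation}
Fix $k\in Y$ and denote the average over $x_k\in Q$ by a bar. We shall apply Eq.~(\ref{dyson}) to the truncated amplitude $\Psi_k=\min(\Psi,\Phi)$, where $\Phi=(\overline{\Psi^2})^{1/2}$. Clearly $|\nabla_k\Psi_k|\le|\nabla_k\Psi|$. For $i\in X$, with $D_i=\nabla_i-b_i$,
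\begin{equation}
|\nabla_i\Psi_k|\le|D_i\Psi|+\big(\overline{|\nabla_i\Psi|^2}\big)^{1/2}+\big(\overline{|D_i\Psi|^2}\big)^{1/2}.
\label{trunc}
\end{equation}
Indeed, the sum of the last two terms bounds $|\nabla_i\Phi|$. It also bounds $|b_i|\Phi$, because $b_i\Psi=\nabla_i\Psi-D_i\Psi$ and $b_i$ is independent of $x_k$.

Let $I_k$ be the set of the other particles that are uncrowded once $k$ is removed. This set does not depend on $x_k$. We use Eq.~(\ref{dyson}), multiplied by $\kappa_k$, in the variable $x_k$ on the disjoint balls of radius $R$ around the particles of $I_k$. For each $i\in X$ we use it again, multiplied by $\kappa_i$, in the variable $x_i$. The domain is now the convex set of points of $Q$ that are within $R$ of $x_k$ and closer to $x_k$ than to the rest of $Y$. This set contains $x_i$ whenever $i\in I_k$ and $|x_i-x_k|<R$. In the sum over $k$ no kinetic or potential energy is used twice, and the moving particle is always crowded. We square Eq.~(\ref{trunc}) with $(a+b)^2\le(1+\epsilon)a^2+(1+\epsilon^{-1})b^2$. The barred terms are integrated only over $|x_i-x_k|<R$, so they acquire a factor $C\epsilon^{-1}(R/s)^3=C\epsilon/\cN$. Up to the stated error, the left side of Eq.~(\ref{remove}) is thus at least
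\begin{equation}
\sum_{k\in Y}\int\mathcal U_k\Psi_k^2,\qquad\mathcal U_k=\sum_{i\in I_k}4\pi a_{ik}\left(\kappa_k+\kappa_i1_{i\in X}\right)U(x_i-x_k)\le\frac C{R^3}.
\end{equation}
Now $\Psi_k^2\ge(1-\epsilon)\Phi^2-\epsilon^{-1}(\Phi-\Psi)^2$, and
$\overline{(\Phi-\Psi)^2}\le2(\overline{\Psi^2}-\overline\Psi^{\,2})\le Cs^2\,\overline{|\nabla_k\Psi|^2}$.
Hence $\int\mathcal U_k\Psi_k^2\ge(1-\epsilon)\av{\overline{\mathcal U_k}}-C\epsilon\av{|u_k|^2}$. Finally, $\sum_k\overline{\mathcal U_k}\ge s^{-3}({\sum}'\lambda_{ik}-C|Y|\sum_i\chi_i)$, and Eq.~(\ref{crowd}) completes the proof of Eq.~(\ref{remove}).

With $X$ empty we obtain a cell bound of the Lieb-Yngvason type \cite{DLY}. If $t^\circ$ is the kinetic energy of the uncrowded particles, then in a normal sector
\begin{equation}
\av h\ge s^3\left(\tfrac12\lambda_1\nu_1^2+\tfrac12\lambda_2\nu_2^2+\lambda\nu_1\nu_2\right)+\tfrac12\av{t^\circ}-C\epsilon\mu\cN .
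\label{cell}
\end{equation}
In an overfull sector we split the particles into groups of between $M\cN/3$ and $M\cN$ members, drop the interactions between groups, and apply Eq.~(\ref{cell}) to each group. For small $\epsilon$ this gives $\av h\ge cM\mu N$, with $c$ independent of $M$. We now fix $M$ so large that $\av h\ge2(\mu_1N_1+\mu_2N_2)$ in these sectors and $M\mu\ge2n_{j,s}$. Completing the square as in Ref.~\cite{Tim}, we find
\begin{align}
\av w&\ge s^3F-C\epsilon\mu\cN\quad\text{(normal)},\qquad\av w\ge\tfrac12\av h\ge c\mu N\quad\text{(overfull)},\label{sector}\\
F&=\tfrac12\big(\sqrt{\lambda_1}\nu_1+\sqrt{\lambda_2}\nu_2-\mu\big)^2+\big(\lambda-\sqrt{\lambda_1\lambda_2}\big)\nu_1\nu_2 .\nonumber
\end{align}
For a pure gas, or for $\lambda>\sqrt{\lambda_1\lambda_2}$, we have $F\ge0$. Then in any state, and in any single sector, a cell satisfies
\begin{equation}
W\ge-C\epsilon\mu\cN,\qquad\av{h+\mu N}\le C(W+\mu\cN).
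\label{apriori}
\end{equation}
For the pure gas $j$, with $W_+=\max(W,0)$, Eq.~(\ref{sector}) also controls the density:
\begin{equation}
\mu\av\Delta\le C(W_++\epsilon\mu\cN),\qquad\Delta=\frac{(N-n_{j,s}s^3)^2}{N+n_{j,s}s^3}.
\label{density}
\end{equation}

Our second estimate gives the cost of adding particles. Let $f_{ik}$ be the zero-energy scattering solution, normalized to $1$ at $R$ and continued by $1$ beyond. It is nondecreasing and satisfies \cite{LSSY}
\begin{equation}
\int\left[(\kappa_i+\kappa_k)|\nabla f|^2+vf^2\right]=\frac{\lambda_{ik}}{1-a_{ik}/R},\qquad\int|\nabla f|\le CR,\qquad\int(1-f^2)\le CR^2 .
\label{scatter}
\end{equation}
Let $0\le z(y)\le C\mu$, with $\sqrt z$ Lipschitz and $|\nabla z|\le C\mu/\xi$. To a configuration $S$ of species 1 we add a random configuration $Z$ of species $j$. Its law is the Poisson law of intensity $z$, weighted by the square of
\begin{equation}
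J=\prod_{y\in Z}f_{1j}\big({\rm dist}(y,S)\big)\prod_{\{y,y'\}\subset Z}f_{jj}(|y-y'|)
\end{equation}
and normalized separately for each $S$. The law of $S$ is therefore unchanged. A new particle has velocity $\nabla\ln\sqrt z+q_i$ with $q_i=\nabla_i\ln J$. The velocity of an old particle changes by $q_i=\nabla_i\ln J-\av{\nabla_i\ln J\,|\,S}$. Let $V_Z$ be the potential energy of the pairs that involve $Z$, and let $N'$ count the old particles within $R$ of the support of $z$. Then, for each $S$,
\begin{align}
\Big\langle\sum_i\kappa_i|q_i|^2+V_Z\Big\rangle&\le\lambda_{1j}\sum_{i\in S}z(x_i)+\frac{\lambda_j}2\int z^2+o(\mu)\Big(N'+\int z\Big),\label{add}\\
\Big\langle\Big|N_Z(Q)-\int_Qz\Big|\Big\rangle&\le o(1)\left[N_S(3Q)+\cN\right].\label{addnumber}
\end{align}

To see this, let $\phi(y)\le1$ be the factor by which $J$ changes when a point $y$ is added to $Z$. The Poisson law gives, for any function $G$,
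\begin{equation}
\Big\langle\sum_{y\in Z}G(y,Z\setminus y)\Big\rangle=\int z(y)\av{\phi(y)^2G(y,Z)}d^3y .
\end{equation}
The density of $Z$ is thus at most $zf_{1j}^2({\rm dist}(y,S))$, and its pair density is at most the product of two such factors with $f_{jj}^2$. Put $\zeta=C\mu R$, so that $\int z|\nabla f|\le\zeta$ and $\zeta^2=o(\mu)$. For an old particle we get $|\av{\nabla_i\ln J\,|\,S}|\le\zeta$ and $\av{|q_i|^2}\le\int z(y)|\nabla f_{1j}(y-x_i)|^2+\zeta^2$. For the new particles $\av{\sum|q_i|^2}=\int z\av{|\nabla\phi|^2}$, where
\begin{equation}
\av{|\nabla\phi(y)|^2}\le\sum_{i\in S}\left(|\nabla f_{1j}|^2+2\zeta|\nabla f_{1j}|\right)(y-x_i)+\int z(y')|\nabla f_{jj}(y-y')|^2d^3y'+\zeta^2 .
\end{equation}
Since $f$ is nondecreasing, each potential in $V_Z$ comes with at most the weight $f^2$ of its own pair. Adding these terms with Eq.~(\ref{scatter}) gives Eq.~(\ref{add}). With $z_Q=\int_Qz$ we also have $0\le z_Q-\av{N_Z}\le C\mu R^2[N_S(3Q)+\cN]$ and $\av{N_Z(N_Z-1)}\le z_Q^2$. Hence $\av{(N_Z-z_Q)^2}\le z_Q+2z_Q(z_Q-\av{N_Z})$, which gives Eq.~(\ref{addnumber}).

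The converse statement follows at once. Average a ground state of the pure gas 1 over translations. By Eq.~(\ref{forget}) the result is still a ground state, and we call it the {\it reference}. Its density is $n_{1,s}[1+o(1)]$, because Eq.~(\ref{density}) holds for every small $\epsilon$. Adding species 2 with constant $z=\eta\mu$ changes $\av K/L^3$ by at most
$\mu^2[\eta(\lambda/\sqrt{\lambda_1}-\sqrt{\lambda_2})+\lambda_2\eta^2/2+o(1)]$.
If $\lambda<\sqrt{\lambda_1\lambda_2}$, this is below $-cP$ for a small fixed $\eta$.

We come to the central step: no state of a pure gas can have an energy in a region that is appreciably below the exact bulk value. Let $\Omega$ be any union of cells, and let $B(\Omega)$ count the cells outside $\Omega$ that touch it. For any $\delta>0$ and all small enough $\mu$, every state of a pure gas obeys
\begin{equation}
W(\Omega)\ge-\delta\mu\cN B(\Omega).
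\label{local}
\end{equation}
With $d(x)$ the distance from $x$ to $\Lambda\setminus\Omega$, we shall show that
\begin{equation}
W(\Omega)\ge-C\sqrt\epsilon\,\mu^2\int_\Omega e^{-cd(x)/\xi}\,d^3x .
\label{local2}
\end{equation}
This is enough. The integral is at most $C\xi^3B(\Omega)$, and since $\Omega$ is also a union of cells of any finer grid, Eq.~(\ref{local2}) can be used with an arbitrarily small $\epsilon$. We take species 1 and write $n=n_{1,s}$. We may replace $P_L$ by the smaller $p_{1,L}$, which leaves the cell bounds intact. Then $W(\Lambda)\ge0$ in every state, and the reference has $W=0$ in every region.

To prove Eq.~(\ref{local2}), we join the given state deep inside $\Omega$ to the reference outside \cite{methods}. Fix an integer $m\ge0$ and put $\tau=d/\xi-5m$. The {\it layer} consists of the cells of $\Omega$ whose centers have $0\le\tau<5$. Let $\Theta(x)=x^4/[x^4+(1-x)^4]$ on $[0,1]$, continued by $0$ below and $1$ above. Draw independent configurations from the two states, and give each particle an independent mark, uniform in $[0,1]$. A particle of the reference survives if its mark is below $\Theta(2-\tau)$. A particle of the given state survives if its mark is below $\Theta(\tau-3)$. The two groups of survivors are too far apart to interact. The sum $\theta(x)$ of the two survival probabilities satisfies
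\begin{equation}
|\nabla\theta|\le C\xi^{-1}[\theta(1-\theta)]^{3/4},
\label{theta}
\end{equation}
so it varies by at most $C\epsilon^2$ in a cell. To the set $S$ of survivors we add particles $Z$ of the same species with $z=n(1-\theta)$. Finally we forget where each particle came from. The result is a state of the pure Bose gas.

Outside the layer, by Eq.~(\ref{forget}), no cell of this new state has more excess than it had in the state that supplies its particles. Let $V_m$ be the volume of the cells of $\Omega$ whose centers have $d<5m\xi$, and let $\Sigma_m$ be the sum of $W_+(Q)$ over these cells in the given state. Call a quantity {\it admissible} if its expectation, summed over the layer, is at most
\begin{equation}
C(\Sigma_{m+1}-\Sigma_m)+C\sqrt\epsilon\,\mu^2V_{m+1}.
\label{adm}
\end{equation}
We shall show that the new excess in the layer is admissible. In a layer cell, $h$, $N$, $\nu$ and $\Delta$ will refer to the parent state, which is the reference if the center has $\tau<5/2$ and the given state otherwise. Let $\cH$ be the sum of $\av{h+\mu N+\mu\cN}$ over the layer. By Eq.~(\ref{apriori}), errors of size $C\sqrt\epsilon\,\cH$ are within the bound (\ref{adm}). By Eqs.~(\ref{sector}) and (\ref{density}), the following are admissible: $\mu\Delta$; the normal-sector parts of $s^3F$ and of $h-\lambda_1N^2/2s^3$; and the overfull-sector part of $h+\mu N+\mu\cN$.

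Consider first the removal of particles from a layer cell. Let $\theta_Q=\max_Q\theta$. Let $X$ be the parent particles in $Q$ with marks below $\theta_Q$, and $Y$ the others, none of which survives. For $i\in X$ let $b_i$ be the conditional expectation of $u_i$ when the positions of $Y$ in $Q$ are integrated out. Let $h_X$ be the energy $h(Q)$ computed with the velocities $b_i$ and with $Y$ deleted. Always $\av{h_X}\le\av h$. In a normal sector, for fixed marks, Eqs.~(\ref{cell}), (\ref{forget}) and (\ref{remove}) give
\begin{equation}
\tfrac12\av{t_X^\circ}-C\epsilon\mu\cN\le\av{h_X}-\frac{\lambda_1|X|^2}{2s^3}\le\av h-\frac{\lambda_1N^2}{2s^3}+C\epsilon\av{h+\mu\cN},
\label{thin}
\end{equation}
where $t_X^\circ$ is the sum of $\kappa_1|b_i|^2$ over the particles that are uncrowded within $X$. Thus the normal-sector part of $t_X^\circ$ is admissible too. The independence of the marks and Eq.~(\ref{addnumber}) give
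\begin{equation}
\sum_{\rm layer}\av{\big||X|-\theta_QN\big|+|N_S-\theta_QN|+|N_Z-(1-\theta_Q)ns^3|}\le C\epsilon^2\cH/\mu .
\label{counts}
\end{equation}

The velocity of a particle in the new state is the conditional expectation of $\beta_i+g_i$ given the final configuration. For a survivor $\beta_i=b_i+q_i$ and $g_i=\nabla\ln\sqrt\theta$. For a new particle $\beta_i=q_i$ and $g_i=\nabla\ln\sqrt{1-\theta}$. If $\hat g_i$ is the conditional expectation of $g_i$, the new kinetic energy in the layer is at most
\begin{equation}
\kappa_1\Big\langle\sum_i\left(|\beta_i|^2+|\hat g_i|^2+2\beta_i\cdot\hat g_i\right)\Big\rangle .
\label{three}
\end{equation}
We combine the first term with the potential energy and the remaining terms of $w$. The product $b_i\cdot q_i$ averages to zero, because $q_i$ has zero mean for given $S$. By Eqs.~(\ref{add}), (\ref{thin}) and (\ref{counts}), the result is an admissible quantity plus the normal-sector part of
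\begin{equation}
s^3\left(\tfrac12\lambda_1\nu'^2-\mu_1\nu'+p_{1,L}\right),\qquad\nu'=\theta_Q\nu+(1-\theta_Q)n .
\end{equation}
This equals $\theta_Q^2s^3F+o(\mu\cN)$ and is admissible as well. The same estimates show that $\av{\sum|\beta_i|^2}\le C\cH$.

The second term of Eq.~(\ref{three}) is small because the origin of a particle cannot be recovered from the final configuration. Equation~(\ref{theta}) gives
\begin{equation}
\Big\langle\sum_{x_i\in Q}|g_i|^2\Big\rangle\le C\mu\max_Q\sqrt{\theta(1-\theta)}\,\av{N+\cN},\qquad\Big\langle\sum_{\rm layer}|g_i|^4\Big\rangle\le C\mu\cH .
\label{gmoments}
\end{equation}
The first bound disposes of the cells in which $\theta(1-\theta)<\epsilon$ somewhere. In any other cell we condition also on $N_S(Q)$ and on the origins of the particles outside $Q$, which can only increase $\av{|\hat g_i|^2}$. If $\pi_i$ is then the probability that particle $i$ is a survivor,
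\begin{equation}
\hat g_i=\frac{(\pi_i-\theta)\nabla\theta}{2\theta(1-\theta)},\qquad|\hat g_i|^2\le\frac{C\mu\,(\pi_i-\theta)^2}{\sqrt{\theta_Q(1-\theta_Q)}}.
\label{ghat}
\end{equation}
Let $\Xi(x;\sigma)$ be the conditional amplitude of the positions $x$ and origins $\sigma$ in $Q$. Exchanging the origins of $i$ and $k$ is the same as exchanging their positions, $x\to x^{ik}$. The Schwarz inequality therefore gives
\begin{equation}
(\pi_i-\pi_k)^2\sum_\sigma\Xi(x;\sigma)^2\le4\sum_\sigma\left[\Xi(x;\sigma)-\Xi(x^{ik};\sigma)\right]^2 .
\end{equation}
We integrate, use the Poincar\'e inequality in $(x_i,x_k)\in Q^2$, and sum over pairs. The mean of the $\pi_i$ is $\pi_0=N_S/(N_S+N_Z)$, so
\begin{equation}
\Big\langle\sum_{\rm layer}(\pi_i-\pi_0)^2\Big\rangle\le Cs^2\Big\langle\sum_{\rm layer}|\beta_i+g_i|^2\Big\rangle\le C\epsilon^4\cH/\mu .
\end{equation}
Moreover, $\sum_{x_i\in Q}(\pi_0-\theta_Q)^2=[(1-\theta_Q)N_S-\theta_QN_Z]^2/(N_S+N_Z)$ is a uniformly Lipschitz function of $N_S$ and $N_Z$. At $N_S=\theta_QN$ and $N_Z=(1-\theta_Q)ns^3$ it is at most $\theta_Q(1-\theta_Q)\Delta$. With Eqs.~(\ref{counts}) and (\ref{ghat}), we conclude that $\av{\sum|\hat g_i|^2}\le C\mu\sum_{\rm layer}\av\Delta+C\sqrt\epsilon\,\cH$. The second term is thus admissible.

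For the third term, call a particle exposed if it is a survivor that is crowded within $X$ in a normal sector, or if it belongs to a pair closer than $R$ that includes a new particle. By Eq.~(\ref{crowd}) and the bounds on the densities of $Z$, the expected number of exposed particles is at most $C\epsilon^2\cH/\mu$. H\"older's inequality and Eq.~(\ref{gmoments}) bound their contribution by $C\cH^{1/2}(\mu\cH)^{1/4}(\epsilon^2\cH/\mu)^{1/4}=C\sqrt\epsilon\,\cH$. For the other particles we use $2\beta_i\cdot\hat g_i\le|\beta_i|^2+|\hat g_i|^2$. They have $|q_i|\le\zeta$, and their $\kappa_1|b_i|^2$ add up to at most $t_X^\circ$ in a normal sector and $h_X$ in an overfull one. The third term is therefore admissible, and so is the whole new excess in the layer.

The new state has $W(\Lambda)\ge0$. Hence the excess of the given state in the cells deeper than the layer is at least the negative of the expression (\ref{adm}). Adding the other cells of $\Omega$ with Eq.~(\ref{apriori}), we obtain, for a constant $C_1$,
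\begin{equation}
W(\Omega)\ge(1+C_1)\Sigma_m-C_1\Sigma_{m+1}-C\sqrt\epsilon\,\mu^2V_{m+1}.
\end{equation}
We average over $m\ge0$ with weights proportional to $[C_1/(1+C_1)]^m$. The $\Sigma$ terms telescope to a multiple of $\Sigma_0=0$, and what remains is Eq.~(\ref{local2}). This proves Eq.~(\ref{local}).

From now on $\lambda>\sqrt{\lambda_1\lambda_2}$. We show next that each dissolved atom costs energy. Let $\eta$ be a small constant, and take $\epsilon$ and $\delta$ much smaller than $\eta^2$. If $N_2(Q)\le\eta\cN$ with probability one in every cell of $\Omega$, then
\begin{equation}
W(\Omega)\ge c\mu\av{N_2(\Omega)}-\delta\mu\cN B(\Omega),
\label{solute}
\end{equation}
and likewise with the species exchanged. For the proof, let $X$ and $Y$ be the particles of species 1 and 2 in a cell. Let $w_1$ be $w$ with all energy terms of species 2, including the interspecies potential, left out. We bound $A=\av{w_1(\Omega)}+\delta\mu\cN B(\Omega)$ in two ways. First, we integrate out species 2, call the resulting velocities $b_i$, and use Eqs.~(\ref{forget}) and (\ref{local}). Second, we fix the positions of species 2 and apply Eq.~(\ref{local}) to the cells of $\Omega$ with $N_2(Q)\le r\eta\cN$. Each omitted cell raises $B$ by at most one, and we integrate over $0<r<1$. The two bounds are
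\begin{equation}
A\ge\sum_{Q\subset\Omega}\Big\langle\sum_{i\in X}\kappa_1|u_i-b_i|^2\Big\rangle,\qquad A\ge\sum_{Q\subset\Omega}\av{\frac{N_2}{\eta\cN}\left(w_1-\delta\mu\cN\right)}.
\end{equation}
Combining them with weights $1-\sqrt\eta$ and $\sqrt\eta$, and restoring species 2, gives
\begin{equation}
W(\Omega)+\delta\mu\cN B(\Omega)\ge\sum_{Q\subset\Omega}\av{(1-\sqrt\eta)\Big(t'+{\sum}'v_{ik}\Big)-\mu_2N_2+\frac{\mu N_2}{\sqrt\eta}\Big(\frac{w_1}{\mu\cN}-\delta\Big)}.
\end{equation}
Consider one cell in one sector. If $\av{w_1}\ge2\sqrt{\lambda_2\eta}\,\mu\cN$, the last two terms already sum to at least $c\mu N_2$. Otherwise Eqs.~(\ref{apriori}) and (\ref{density}), applied to species 1, show that $|\nu_1-n_{1,s}|\le C\eta^{1/4}\mu$, $\av{t_X}\le C\mu\cN$ and $\av{w_1}\ge-C\epsilon\mu\cN$. The sector is then normal, and by Eq.~(\ref{remove}) it contributes at least
$\mu N_2(\lambda/\sqrt{\lambda_1}-\sqrt{\lambda_2}-C\eta^{1/4})$.
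This is at least $c\mu N_2$ for small $\eta$, which proves Eq.~(\ref{solute}).

A phase boundary also costs energy. To locate it we use smoothed counts $\tilde N_j(Q)=\sum\varphi_Q(x_i)$, summed over species $j$. Here $0\le\varphi_Q\le1$ equals $1$ on $Q$, vanishes outside $3Q$ and has $|\nabla\varphi_Q|^2\le C\varphi_Q/s^2$. Suppose that with probability one $\tilde N_2(Q)\ge\eta\cN/2$ and, in addition, either $\tilde N_1(Q)\ge\eta\cN/2$ or $\tilde N_2(Q')\le\eta\cN$ for some cell $Q'$ touching $Q$. Then
\begin{equation}
W(5Q)\ge c\eta^2\mu\cN .
\label{defect}
\end{equation}
To see this, treat $5Q$ as a single cell, with $\epsilon$ replaced by $\sqrt5\epsilon$, and fix a sector. We may assume that the sector is normal and has excess below $\mu\cN$, so that $\av t\le C\mu\cN$. Let $\psi$ be one of the functions $\varphi$ minus its mean over $5Q$. The $L^1$ Poincar\'e inequality for $\Psi^2$ gives $|\av{\psi(x_i)\psi(x_k)}|\le Cs\av{|u_i|}$ for $i\ne k$. Hence
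\begin{equation}
\Big\langle\Big(\tilde N_j-\nu_j\int\varphi\Big)^2\Big\rangle\le N+CNs\sqrt{N\av t}\le C\epsilon^2\cN^2 .
\end{equation}
With positive probability, all the counts in the hypothesis are thus within $C\epsilon\cN$ of $\nu_j\int\varphi$. Since $s^3\le\int\varphi\le27s^3$, it follows that $\nu_2\ge\eta\mu/60$, and that either $\nu_1\ge\eta\mu/60$ or $\nu_2\le2\eta\mu$. In both cases $F\ge c\eta^2\mu^2$, and Eq.~(\ref{sector}) gives Eq.~(\ref{defect}).

We now divide the box into phases, in the spirit of Peierls \cite{methods}. Given the configuration, label each cell $j$-dense with probability $\sin^2\vartheta$, and $j$-sparse otherwise, independently for each cell and species. The angle $\vartheta$ is $0$ for $\tilde N_j(Q)\le\eta\cN/2$, is $\pi/2$ for $\tilde N_j(Q)\ge\eta\cN$, and is linear in between. Cells that touch count as connected. Let $\Gamma$ be the union of those connected components of 2-sparse cells that contain a 1-dense cell. Let $D$ be the set of 2-dense cells that are also 1-dense or that touch $\Gamma$, and let $N_D$ be their number. We record only $\gamma=(\Gamma,D)$. In this way a void inside a pure phase is not counted as a boundary. If $G_\gamma^2$ is the probability of $\gamma$ given the configuration, then $\sum_\gamma G_\gamma^2=1$. Let $W_\gamma$ be the total excess of the normalized state proportional to $G_\gamma\Psi$. The product rule gives the localization formula
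\begin{equation}
W(\Lambda)=\sum_\gamma\av{G_\gamma^2}W_\gamma-\Big\langle\sum_{\gamma,i}\kappa_i|\nabla_iG_\gamma|^2\Big\rangle .
\label{ims}
\end{equation}

For each $\gamma$ choose a maximal family of disjoint cubes $5Q$ with $Q\in D$. There are at least $N_D/9^3$ of them, and Eq.~(\ref{defect}) applies to each in the state $G_\gamma\Psi$. Remove these cubes and the rest of $D$ from the box. Call what remains of $\Gamma$ the region $\Omega_1$, and what remains of its complement $\Omega_2$. The cells of $\Omega_1$ are 2-sparse. Those of $\Omega_2$ are 1-sparse, since a 1-dense cell belongs to $\Gamma$ or to $D$. Every outside cell that touches $\Gamma$ belongs to $D$, so the two regions do not touch and $B(\Omega_j)\le CN_D$. We apply Eq.~(\ref{solute}) to both regions and Eq.~(\ref{apriori}) to the leftover cells of $D$. The errors total at most $C(\epsilon+\delta)\mu\cN N_D$, which is small compared with the gain from Eq.~(\ref{defect}). With $\eta$, $\epsilon$ and $\delta$ now fixed and absorbed into the constants,
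\begin{equation}
W_\gamma\ge c\mu\left(\av{N_{\rm min}}_\gamma+\cN N_D\right),\qquad N_{\rm min}=N_2(\Omega_1)+N_1(\Omega_2).
\label{branch}
\end{equation}

It remains to check that the last term of Eq.~(\ref{ims}) contains no volume error. Call a label pivotal if changing it alone changes $\gamma$. As a function of one angle, $G_\gamma^2=A_0+A_1\sin^2\vartheta+A_2\cos^2\vartheta$, where $A_0$ collects the cases in which that label is not pivotal. Hence $|\partial G_\gamma/\partial\vartheta|^2\le A_1\cos^2\vartheta+A_2\sin^2\vartheta$, and the sum of this bound over $\gamma$ is the probability that the label is pivotal. A particle affects at most 27 angles. Each angle has $\sum_i|\nabla_i\vartheta|^2\le C/(\cN s^2)=o(\mu)$, and this sum vanishes if $\tilde N_j(Q)=0$. The last term of Eq.~(\ref{ims}) is therefore $o(\mu)$ times the expected number of pivotal labels $(Q,j)$ with $\tilde N_j(Q)>0$.

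These labels are few. At most $CN_D$ of them have $3Q$ inside neither $\Omega_1$ nor $\Omega_2$. Of the others, at most $27N_{\rm min}$ refer to the minority species. If $3Q\subset\Omega_2$, the label $(Q,2)$ is not pivotal, because changing it only joins or splits components without a 1-dense cell. If $3Q\subset\Omega_1$, the label $(Q,1)$ is pivotal only when $Q$ is the sole 1-dense cell of its component, and $\Gamma$ has at most $26N_D+1$ components. The error is thus $o(\mu)\av{N_{\rm min}+N_D+1}$, and Eqs.~(\ref{ims}) and (\ref{branch}) give
\begin{equation}
W(\Lambda)\ge\frac12\sum_\gamma\av{G_\gamma^2}W_\gamma-\mu .
\label{final}
\end{equation}
Since $\mathcal M\le N_{\rm min}+CN_D$, this proves Eq.~(\ref{mixed}). Dividing by $L^3$ shows that $p\le P$ on the coexistence curve. Away from the curve, we raise the chemical potential of the gas with the lower pressure until the curve is reached, which cannot decrease $p$. The case $\mu_1,\mu_2\le0$ and the inequality $p\ge\max(p_1,p_2)$ are immediate. This completes the proof of Eq.~(\ref{main}).

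The surface energy follows from the same decomposition. We sum the second bound of Eq.~(\ref{apriori}) over the cells outside $\Omega_2$, and use Eqs.~(\ref{solute}) and (\ref{branch}). This gives $\mu\av{N_1}_\gamma\le CW_\gamma+C\mu^2|\Gamma|$. Likewise $\mu\av{N_2}_\gamma\le CW_\gamma+C\mu^2|\Lambda\setminus\Gamma|$. If $N_j\ge\alpha n_{j,s}L^3$ for both species, then either $W_\gamma\ge c\alpha\mu^2L^3$, or both $\Gamma$ and its complement have volume at least $c\alpha L^3$. In the second case the isoperimetric inequality gives $N_Ds^2\ge c\alpha^{2/3}L^2$. Equations~(\ref{branch}) and (\ref{final}) then yield Eq.~(\ref{surface}). The many-body surface tension is thus at least of the order $P\xi$ estimated in Ref.~\cite{Tim}.

Experiments fix the densities rather than the chemical potentials. For small $n_1,n_2>0$, the supremum of $\mu_1n_1+\mu_2n_2-p$ is reached at small chemical potentials, because $p\ge\max(p_1,p_2)$. By Eq.~(\ref{main}) it is reached on the coexistence curve, and
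\begin{equation}
e(n_1,n_2)=\min_{0<x<1}\left[x\,e_1\!\left(\frac{n_1}x\right)+(1-x)\,e_2\!\left(\frac{n_2}{1-x}\right)\right].
\label{lever}
\end{equation}
The ground states at these densities have $\av K+P_LL^3=o(L^3)$ as $L\to\infty$. By Eq.~(\ref{mixed}), the fraction of cells that hold both species tends to zero. Equation~(\ref{lever}) also carries any expansion for the pure gases over to the mixture. For the potentials considered here it is known that $e_j(n)=\frac12\lambda_jn^2[1+\frac{128}{15\sqrt\pi}(na_j^3)^{1/2}+o(\sqrt n)]$, where $a_j$ is the scattering length within species $j$ \cite{LHY}. Put $\bar\mu=\sqrt{\lambda_1}n_1+\sqrt{\lambda_2}n_2$ and $\bar n_j=\bar\mu/\sqrt{\lambda_j}$. As $\bar\mu\to0$ at fixed $n_1/n_2$, the minimizing $x$ tends to $n_1/\bar n_1$, and
\begin{equation}
e(n_1,n_2)=\frac{\bar\mu^2}2\Big[1+\frac{128}{15\sqrt\pi}\sum_{j}\frac{n_j}{\bar n_j}\big(\bar n_ja_j^3\big)^{1/2}+o(\sqrt{\bar\mu})\Big].
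\end{equation}

In summary, $\lambda=\sqrt{\lambda_1\lambda_2}$ is the low-density threshold for complete separation in the full many-body problem. Above it, the mixture has exactly the thermodynamics of two pure gases at equal pressure, and their boundary costs an energy at least proportional to its area. Across the coexistence curve the density of each species jumps between zero and $n_{j,s}[1+o(1)]$. Below the threshold, mixing lowers the energy.

The result suggests a simple test. Once a dilute mixture has separated, increasing the interspecies repulsion leaves its bulk energy exactly unchanged, so the interspecies contact per unit volume vanishes in a large sample. Several questions remain open. We have not computed $\mu_0$ or the sharp constant in Eq.~(\ref{surface}). Our $\mu_0$ shrinks as $\lambda$ approaches $\sqrt{\lambda_1\lambda_2}$, which leaves room for the effects predicted close to the threshold \cite{beyond}. Attractive forces and nonzero temperature lie outside the present argument.

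\begin{thebibliography}{99}

\bibitem{Tim} E. Timmermans, Phys. Rev. Lett. {\bf 81}, 5718 (1998).

\bibitem{tension} P. Ao and S. T. Chui, Phys. Rev. A {\bf 58}, 4836 (1998); R. A. Barankov, Phys. Rev. A {\bf 66}, 013612 (2002); B. Van Schaeybroeck, Phys. Rev. A {\bf 78}, 023624 (2008); J. O. Indekeu, C.-Y. Lin, N. V. Thu, B. Van Schaeybroeck and T. H. Phat, Phys. Rev. A {\bf 91}, 033615 (2015).

\bibitem{beyond} P. Naidon and D. S. Petrov, Phys. Rev. Lett. {\bf 126}, 115301 (2021); A. Rakhimov, T. Abdurakhmonov, Z. Narzikulov and V. I. Yukalov, arXiv:2206.05430.

\bibitem{MNO} A. Michelangeli, P. T. Nam and A. Olgiati, {\it Ground state energy of mixture of Bose gases}, arXiv:1803.05413.

\bibitem{Oli} M. Olivieri, {\it A Lee-Huang-Yang type expansion for the thermodynamic energy density of a dilute mixture of Bose gases}, arXiv:2505.15976.

\bibitem{earlier} Reference~\cite{MNO} derives the Gross-Pitaevskii functional for a trapped mixture in the Gross-Pitaevskii scaling limit, assuming miscibility or a unique minimizer. Reference~\cite{Oli} expands the energy in the thermodynamic limit for equal masses and $\lambda^2\le\lambda_1\lambda_2$. Demixing in the continuum is known for the Widom-Rowlinson model at positive temperature and high activity: see D. Ruelle, Phys. Rev. Lett. {\bf 27}, 1040 (1971), and, for quantum particles with Boltzmann statistics, D. Ioffe, J. Stat. Phys. {\bf 106}, 375 (2002).

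\bibitem{Ruelle} D. Ruelle, {\it Statistical Mechanics: Rigorous Results} (Benjamin, New York, 1969).

\bibitem{DLY} F. J. Dyson, Phys. Rev. {\bf 106}, 20 (1957); E. H. Lieb and J. Yngvason, Phys. Rev. Lett. {\bf 80}, 2504 (1998). The soft potential, the nearest-neighbor correlation factor and the splitting of overfull cells come from these papers.

\bibitem{LSSY} E. H. Lieb, R. Seiringer, J. P. Solovej and J. Yngvason, {\it The Mathematics of the Bose Gas and its Condensation} (Birkh\"auser, Basel, 2005), Chap.~2 and App.~C.

\bibitem{HO} This is the monotonicity of Fisher information. For wave functions see M. Hoffmann-Ostenhof and T. Hoffmann-Ostenhof, Phys. Rev. A {\bf 16}, 1782 (1977).

\bibitem{methods} Local energy bounds have been obtained by cutting and pasting in classical problems: G. Alberti, R. Choksi and F. Otto, J. Amer. Math. Soc. {\bf 22}, 569 (2009); S. Armstrong and S. Serfaty, Ann. Probab. {\bf 49}, 46 (2021). Averaging over layers is a device of De Giorgi. Contours go back to R. Peierls, Proc. Cambridge Philos. Soc. {\bf 32}, 477 (1936). Equation~(\ref{ims}) is the IMS formula, and the Poisson identity used for Eq.~(\ref{add}) is that of Mecke and of Georgii, Nguyen and Zessin.

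\bibitem{LHY} The lower bound is due to S. Fournais and J. P. Solovej, {\it The energy of dilute Bose gases II: The general case}, arXiv:2108.12022. The upper bound in this generality is due to G. Basti, M. Brooks, S. Cenatiempo, A. Olgiati and B. Schlein, arXiv:2609.25314.

\end{thebibliography}
\end{document}
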